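\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}

\title[Scattering poles for two convex obstacles]{Scattering poles for two strictly convex obstacles beyond logarithmic neighborhoods of the real axis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

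\begin{abstract}
Iantchenko expanded the scattering poles of two strictly convex analytic obstacles in logarithmic neighborhoods of the real axis, under a non-resonance and a Diophantine condition. We obtain complete expansions for $\Im\lambda\le c(\Re\lambda)^{1/3}/\ln\Re\lambda$ without the Diophantine condition, and also for two balls. With no arithmetic condition at all, the poles in this region are governed by a matrix Birkhoff normal form. For boundaries that are Gevrey of order $\sigma\ge3$ and analytic near the trapped ray, the exponent is $1/\sigma$. An instability theorem in the plane shows that this region, including the logarithm, is optimal for uniform estimates in each of these classes. For $C^\infty$ boundaries the expansions can fail in any region wider than a strip.
\end{abstract}
\maketitle

\section{Earlier results on the location of the poles.}

\subsection{Introduction}
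Let $\Omega_1,\Omega_2\subset\R^{n+1}$, $n\ge1$, be disjoint compact convex sets whose boundaries $\Gamma_1,\Gamma_2$ are smooth and have positive principal curvatures. The \emph{resonances}, or scattering poles, are the poles of the exterior Dirichlet resolvent $(-\Delta-\lambda^2)^{-1}$, continued from $\Im\lambda<0$. Thus they lie in $\Im\lambda>0$. We consider those near the positive real axis.

A single strictly convex obstacle has no large poles with $\Im\lambda\le c|\lambda|^{1/3}$; see \cite{BLR} for analytic and \cite{HL} for smooth boundaries. Two obstacles trap the segment joining the points $a_j\in\Gamma_j$ that realize their distance $d$. Let $e^{\pm\mu_j}$, $\mu_j>0$, be the eigenvalues of its linearized Poincar\'e map. The pseudo-poles of \cite{BGR} are
\[
\lambda^0_{\alpha,m}=\frac{\pi m}{d}+\frac{i}{2d}\sum_{j=1}^n\mu_j\Big(\alpha_j+\frac12\Big),\qquad \alpha\in\N^n,\ m\in\N .
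\]

\subsection{Two obstacles: Ikawa, G\'erard and Iantchenko}
Ikawa \cite{Ik} found the first row of poles. G\'erard \cite{Ge} found all the poles in any strip $\Im\lambda\le A$. Iantchenko \cite[Theorem 2]{Ia} reached the regions $\Im\lambda\le A\ln\Re\lambda$. He assumed analytic boundaries, the non-resonance condition
\begin{equation}\label{NR}
\mu_1,\dots,\mu_n\ \text{ are linearly independent over }\mathbb Z,
\end{equation}
and a Diophantine lower bound for $|\mu\cdot(\alpha-\beta)|$. His is the strongest result for obstacles that we know of. (We have not been able to consult Ikawa's conference paper \cite{Ik2}.) For closed hyperbolic orbits of analytic operators without boundary, where there is no diffraction, see \cite{GS}, and for deeper regions \cite{Sj} and the note \cite{LR}.

Let $H_{j,+}f$ be the outgoing solution outside $\Omega_j$ with boundary value $f$. Let $H_jf$ be its restriction to the other boundary, and put $M=H_2H_1$, a smoothing operator on $\Gamma_1$. We use the following reduction; see \cite{Ge}, \cite[Lemma 1]{Ia}, and also \cite{NSZ}.

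\begin{lemma}\label{l:M}
In a region containing no resonance of $\Omega_1$ or of $\Omega_2$ alone, the resonances of the pair coincide, with multiplicities, with the zeros of $\det(I-M(\lambda))$.
\end{lemma}

\section{Statement of the results.}

Fix $\sigma\ge3$ and put $\gamma=1/\sigma$. Our hypothesis is
\begin{equation}\tag{H}
\Gamma_j\text{ is of Gevrey class }G^\sigma\text{ and is analytic near }a_j,\quad j=1,2.
\end{equation}
Analytic boundaries satisfy (H) with $\gamma=1/3$. Put
\begin{gather*}
\Lambda(c,B)=\{\Re\lambda>B,\ 0\le\Im\lambda\le c(\Re\lambda)^\gamma/\ln\Re\lambda\},\\
\cW_h=\{\tfrac12<h\Re\lambda<2,\ |\Im\lambda|<c_0h^{-\gamma}/\ln(1/h)\},\qquad
H_0=\tfrac12\sum_j\mu_j(x_j^2-\partial_{x_j}^2).
\end{gather*}

\begin{theorem}\label{t:1}
Assume {\rm(H)}. There are $c_0,c_1>0$ and operators $F_1,F_2,\dots$ on $\R^n$, determined by the Taylor series of the boundaries at $a_1,a_2$, with the following properties. Each $F_j$ is a polynomial in $(x,\partial_x)$ of degree at most $j+2$, has the parity of $j$, and commutes with $H_0$. Given $N$, for $r$ large and $h$ small, the resonances in $\cW_h$ coincide, with multiplicities, with the zeros of
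\begin{equation}\label{det}
\det\Big(I-e^{-2id\lambda}\big(e^{-F^r(\lambda)}+\mathcal E(\lambda)\big)e^{-H_0}\Big),\qquad F^r=\sum_{j=1}^r(i\lambda)^{-j/2}F_j .
\end{equation}
The determinant is taken on the range of $1_{H_0\le c_1h^{-\gamma}}$, and $\mathcal E$ is a holomorphic matrix with $\|\mathcal E\|=O(h^N)$.
\end{theorem}

\begin{corollary}\label{c:1}
Assume {\rm(H)}. For suitable $c,B,C$, the resonances in $\Lambda(c,B)$ lie in the union of the discs of radius $C(1+|\alpha|)^{3/2}m^{-1/2}$ about the points $\lambda^0_{\alpha,m}\in\Lambda(2c,B/2)$. Each component of this union contained in $\Lambda(c,B)$ contains as many resonances as pseudo-poles, counted with multiplicity.
\end{corollary}

These radii tend to zero uniformly. When the normal form is diagonal we get complete expansions.

\begin{theorem}\label{t:2}
Assume {\rm(H)}. Assume either \eqref{NR}, or that the boundaries are rotationally symmetric about the line $a_1a_2$ near $a_1,a_2$. Then there are $c,B>0$ and coefficients $g_j(\alpha)=O_j((1+|\alpha|)^{j+1})$ such that the resonances in $\Lambda(c,B)$, repeated according to multiplicity, can be labelled by distinct pairs $(\alpha,m)$ so that, for every $r\ge0$,
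\[
\lambda(\alpha,m)=\lambda^r_{\alpha,m}+O_r\Big(\frac{(1+|\alpha|)^{r+2}}{m^{r+1}}\Big),\qquad
\lambda^r_{\alpha,m}=\lambda^0_{\alpha,m}+\sum_{j=1}^r\frac{g_j(\alpha)}{m^j}.
\]
The labels satisfy $\lambda^0_{\alpha,m}\in\Lambda(2c,B/2)$, and every pair with $\lambda^0_{\alpha,m}\in\Lambda(c/2,2B)$ occurs. Under \eqref{NR}, $g_j$ is a polynomial.
\end{theorem}

The proofs give constants that are uniform for a sequence of boundaries which converges in $C^\infty$, is bounded in $G^\sigma$, and is constant near $a_1,a_2$.

To discuss optimality let $n=1$, so that \eqref{NR} is automatic. Let $N_0$ be a large absolute integer, fixed in Section \ref{s:inst}. Draw closed discs of radius $m^{-N_0}$ about the points $\lambda^{2N_0}_{\alpha,m}$, $\alpha\le m^{1/3}$. Call the pair \emph{regular} in an open disc $\mathcal D$ if all resonances in $\mathcal D$ lie in these small discs, and each small disc contained in $\mathcal D$ contains exactly one. Theorem \ref{t:2} gives regularity in its region at high frequency.

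\begin{theorem}\label{t:3}
Let $n=1$ and assume {\rm(H)} with $\sigma=3$. Every neighborhood of $a_1$ contains a closed arc $I\subset\Gamma_1\setminus\{a_1\}$ for which there are $c,C>0$ with the following property. For $k$ large and $C\ln k\le\ell\le ck^{1/3}$, there is a normal displacement $\rho$ of $\Gamma_1$, supported in $I$, with
\[
|\partial^j\rho|\le e^{-\ell}C^{j+1}(k+j^2)^j\quad\text{for all }j,
\]
such that the displaced pair is not regular in the disc $|\lambda-k|<C\ell/\ln k$.
\end{theorem}

For $\ell=ck^{1/\sigma}$, $\sigma\ge3$, these displacements tend to $0$ in $G^\sigma$ and do not change the $g_j$. So the region of the uniform Theorem \ref{t:2} is optimal up to the constant $c$, for every $\sigma\ge3$. Also, G\'erard's strips cannot be enlarged for general smooth boundaries.

\begin{corollary}\label{c:2}
If $\Theta(k)\to\infty$, there is a pair of strictly convex $C^\infty$ obstacles in the plane for which the conclusion of Theorem \ref{t:2} fails in $\{\Im\lambda\le\Theta(\Re\lambda),\ \Re\lambda>B\}$ for every $B$.
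\end{corollary}

Two questions are left open. We do not prove that the region is optimal among globally analytic obstacles, although we expect creeping rays to act there like the perturbation $\rho$. Without \eqref{NR} or symmetry, the matrices $F^r$ need not be normal, and we do not deduce expansions of individual poles from \eqref{det}.

We use the complex scaling up to the boundary of \cite{HL,SZ}. It replaces the propagation theorem of Lebeau \cite{Le} used in \cite{Ia}. The escape function of \cite{Ia} is replaced by a chain of rotated contours, joined by a Grushin problem \cite{SZ2} modelled on Williams' shift equivalence \cite{Wi}. The formal normal form follows \cite{Sj2,IS,Ia}. Large resolvents away from the real axis, and the resulting instability of resonances, appear in other settings in \cite{DW,BFRZ} and numerically in \cite{JMA}.

Section \ref{s:one} treats the reflection by one obstacle. Section \ref{s:gr} reduces $M$ to an operator with an almost Gaussian kernel. Section \ref{s:bnf} proves Theorem \ref{t:1}, Section \ref{s:model} proves Theorem \ref{t:2} and Corollary \ref{c:1}, and Section \ref{s:inst} proves Theorem \ref{t:3} and Corollary \ref{c:2}.

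\section{Reflection by one obstacle.}\label{s:one}

Throughout, $\lambda=k+i\tau\in\cW_h$ with $c_0\le1$, and
\[
s=i\lambda,\qquad z=e^{-2ds},\qquad T=h^{-\gamma}\le h^{-1/3}.
\]
Note that $h^{-C}e^{C|\tau|}=e^{o(T)}$. A quantity is \emph{negligible} if it is $O(e^{-cT})$ for some $c>0$. A \emph{symbol} is a function holomorphic in a fixed complex neighborhood and in $\lambda\in\cW_h$, with a uniform asymptotic expansion $\sum_{j\ge0}b_js^{-j}$ whose coefficients do not depend on $h$.

\begin{lemma}\label{l:sign}
Let $\Psi$ be real analytic with a non-degenerate minimum at $0$. There are $\eta,r,c>0$ such that, for real $u,v$ with $|u|\le r$ and $|v-\vartheta u|\le\eta\vartheta|u|$, $0<\vartheta\le2$,
\[
|e^{-s\Psi(u-iv)}|\le e^{C|\tau|-ck\vartheta|u|^2}.
\]
\end{lemma}
\begin{proof}
We have $\Im\Psi(u-iv)=-\Psi''(0)u\cdot v+O(|v||u|^2)$ and $|e^{-s\Psi}|=e^{k\Im\Psi+\tau\Re\Psi}$.
\end{proof}

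\subsection{Complex scaling}
Let $\Gamma$ be one of the boundaries, $\nu$ its outward normal and $\mathsf S>0$ its shape operator. In the global exterior coordinates $p+t\nu(p)$,
\[
\Delta=J^{-1}\partial_tJ\partial_t+J^{-1}\operatorname{div}_\Gamma J(1+t\mathsf S)^{-2}\nabla_\Gamma,\qquad J=\det(1+t\mathsf S).
\]
Replace $t$ by $\omega t$, $\omega=e^{-i\pi/4}$, call the result $\Delta_\omega$, and put $\cP=h^2(s^2-\Delta_\omega)$. Use the measure $(1+t)^ndt\,dp$. Let $\cV$ be the space with norm
\[
\|u\|_{\cV}^2=\|u\|^2+\|h\partial_tu\|^2+\|(1+t)^{-1}h\nabla_\Gamma u\|^2,
\]
and let $\cV_0$ be the subspace with zero trace. The form of $\cP$ is $q=q_0+O(h+h|\tau|)=q_0+o(h^{2/3})$, where
\[
q_0(u,v)=\int i\,h\partial_tu\,h\partial_t\bar v+(1+\omega t\mathsf S)^{-2}h\nabla_\Gamma u\cdot h\nabla_\Gamma\bar v-(hk)^2u\bar v .
\]
The next estimate is a version of that in \cite{HL}.

\begin{lemma}\label{l:HL}
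$\cP:\cV_0\to\cV_0^*$ is invertible, and $\|\cP^{-1}\|\le Ch^{-2/3}$.
\end{lemma}
\begin{proof}
Put $\beta=\min(t,1)$. The eigenvalues of $(1+\omega t\mathsf S)^{-2}$ have positive real part, modulus $O((1+t)^{-2})$, and imaginary part at least $c\beta(1+t)^{-2}$. Hence
\[
\|h\partial_tu\|^2+\|\beta^{1/2}(1+t)^{-1}h\nabla_\Gamma u\|^2\le C\Im q_0(u,u).
\]
The real part of $q_0(u,\beta u)$ then gives
\[
\|\beta^{1/2}u\|^2\le C\big(|q_0(u,u)|+|q_0(u,\beta u)|+h\|u\|_{\cV}^2\big).
\]
Poincar\'e's inequality on $0<t<h^{2/3}$ gives $h^{2/3}\|u\|^2\le C(\|h\partial_tu\|^2+\|\beta^{1/2}u\|^2)$. Finally, $\Re q_0(u,u)+(hk)^2\|u\|^2$ controls $\|h\nabla_\Gamma u\|^2$ on $t\le1$. So
\[
h^{2/3}\|u\|_{\cV}^2\le C\big(|q_0(u,u)|+|q_0(u,\beta u)|\big).
\]
Since $q_0$ is complex symmetric, the adjoint obeys the same estimate. The error $q-q_0$ is absorbed.
\end{proof}

Let $u\in\cV$ solve $\cP u=0$ with trace $g$, and put $\mathcal Ng=\omega^{-1}\partial_tu|_{t=0}$. Then
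\begin{equation}\label{weak}
q(u,v)=-h^2\omega^{-1}\int_\Gamma(\mathcal Ng)\bar v\,dp,\qquad v\in\cV .
\end{equation}
The operator $\mathcal N$ is the outgoing Dirichlet-to-Neumann map. Indeed, for $|\arg\omega|<\pi/3$ and $|\arg(\omega s)|<\pi/2$, the scaled Dirichlet problem is a holomorphic Fredholm family. For $\omega>0$ it is a reparametrization of the original problem, so the meromorphic family $\mathcal N$ does not depend on $\omega$. In particular $\cW_h$ contains no resonance of a single obstacle. By elliptic regularity, $\mathcal N$ is $O(h^{-C})$ from $C^l$ to $C^0$ for some fixed $l$.

\begin{lemma}\label{l:loc}
Let $U'\Subset U\subset\Gamma$ be open. Let $v$ be smooth on $\overline U\times[0,t_0]$ and equal to $g\in C^\infty(\Gamma)$ on $U\times\{0\}$. Then on $U'$
\[
|\mathcal Ng-\omega^{-1}\partial_tv|\le Ch^{-C}\Big(\|\cP v\|_{C^l}+e^{-ch^{-1/3}}\big(\|g\|_{C^l}+\|v\|_{C^l}\big)\Big).
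\]
\end{lemma}
\begin{proof}
Let $\chi$ be supported in $U\times[0,t_0)$ and equal to $1$ near $\overline{U'}\times\{0\}$. Then $\chi(u-v)\in\cV_0$, and its image under $\cP$ is $-\chi\cP v+[\cP,\chi](u-v)$. Choose a smooth $\psi\le0$, constant for large $t$, zero near $\overline{U'}\times\{0\}$ and negative on $\supp\nabla\chi$. Conjugation by $\exp(\eta h^{-1/3}\psi)$ changes $q$ by $O(\eta h^{2/3})$, so Lemma \ref{l:HL} persists for small $\eta$. This bounds $u-v$ in $H^1$ near $\overline{U'}\times\{0\}$. Elliptic regularity up to the boundary finishes the proof.
\end{proof}

\subsection{Reduction to a hyperplane}
Put $a_1=(0,-d/2)$ and $a_2=(0,d/2)$. For a small $\delta>0$ let
\[
\theta=\delta h^{1-\gamma},\qquad \Sigma_\theta=e^{-i\theta}\R^n\times\{0\},\qquad\text{so that }k\theta\asymp\delta T .
\]
Let $G$ be the outgoing fundamental solution of $s^2-\Delta$. Let $P(p,y)=-2\operatorname{sgn}(p_{n+1})\partial_{p_{n+1}}G(p,y)$ be the Poisson kernel of the half-spaces $\pm p_{n+1}>0$. By the asymptotics of Hankel functions, $2sG$ and $P$ are locally of the form $s^{n/2}e^{-s\dist}b$, with $b$ a symbol and $\dist$ the holomorphic extension of the distance. For $p\in\Gamma_j$ and $x\in\Sigma_\theta$ we have $\Im\dist(p,x)\le\theta(C-c|x|)$. Hence
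\begin{equation}\label{crude}
|G(x,p)|+|P(p,x)|\le e^{\delta T(C-c|x|)},
\end{equation}
and likewise for derivatives in $p$.

Define $\mathrm{Out}_jf=H_{j,+}f|_{\Sigma_\theta}$ by Green's formula, and $\mathrm{In}_ju=\int_{\Sigma_\theta}P(\cdot,y)u(y)\,dy\,|_{\Gamma_j}$. Then $H_1=\mathrm{In}_2\mathrm{Out}_1$ and $H_2=\mathrm{In}_1\mathrm{Out}_2$. For $s>0$ this is Poisson's formula followed by a rotation of the contour. It extends analytically to $|\arg s-\theta|<\pi/2$, a sector that contains $\cW_h$. Therefore
\begin{equation}\label{RR}
\det(I-M)=\det(I-\cT),\qquad \cT=R_1R_2,\qquad R_j=\mathrm{Out}_j\mathrm{In}_j .
\end{equation}
Green's formula, outside and inside the obstacle, gives the kernel
\[
R_j(x,y)=\int_{\Gamma_j}G(x,p)w_y(p)\,dp,\qquad w_y=(\partial_\nu-\mathcal N)P(\cdot,y).
\]
Until $\delta$ is fixed, $A$ denotes a bound $e^{C\delta T}$, and constants in exponents do not depend on $\delta$.

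\begin{lemma}\label{l:ns}
Let $x,y$ range over a bounded part of $\Sigma_\theta$, and put $\Phi(p)=|p-\Re x|+|p-\Re y|$. If $\chi\in G^\sigma(\Gamma)$ and $|\nabla_\Gamma\Phi|\ge c$ near $\supp\chi$, then $\int\chi G(x,\cdot)w_y\,dp=O(Ae^{-cT})$.
\end{lemma}
\begin{proof}
Choose a $G^\sigma$ vector field $V$ on $\Gamma$ with $V\Phi=1$ near $\supp\chi$. Its flow $\kappa_\zeta$ is $G^\sigma$ in $(\zeta,p)$. Put $\phi(p)=|p-\Re y|$. The functions $e^{ik\phi}P(\cdot,y)$, $e^{ik\phi}\partial_\nu P(\cdot,y)$ and $e^{ik|p-\Re x|}G(x,\cdot)$ are $A$ times bounded families in $G^\sigma(\Gamma)$.

Let $u$ be the scaled solution with trace $P(\cdot,y)$, and put $u_\zeta(p,t)=(e^{ik\phi}u)(\kappa_\zeta p,t)$. Transform $q$ in the same way, pulling back test functions as densities. We get forms $q_\zeta$ whose $j$th Taylor coefficient at $\zeta=0$ has norm at most $C^{j+1}j!^{\sigma-1}$. The form at $\zeta=0$ is conjugate to $q$ by $e^{ik\phi}$, so Lemma \ref{l:HL} applies to it.

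Put $L=h^{\gamma-1}=T^{\sigma-1}$. Then $h^{-2/3}\le L$, and $j!^{\sigma-1}\le L^{j-1}$ for $1\le j\le T$. Differentiating the equation, we find that the Taylor coefficients $u_j$ of $u_\zeta$ satisfy
\[
\|u_j\|_{\cV}\le A(CL)^j+\sum_{i=1}^j(CL)^i\|u_{j-i}\|_{\cV},\qquad j\le T.
\]
Thus $\|u_j\|_{\cV}\le A(C'L)^j$. By \eqref{weak},
\[
\|V^j(e^{ik\phi}w_y)\|_{H^{-1/2}}\le A\,j!\,(CL)^j,\qquad j\le T .
\]
Write the integral as $\int e^{-ik\Phi}f=(ik)^{-j}\int e^{-ik\Phi}(V+\operatorname{div}V)^jf$. By Leibniz' rule it is at most $A\,j!\,(ChL)^j\le A(Cj/T)^j$. Take $j=\lfloor T/(eC)\rfloor$.
\end{proof}

Parametrize $\Gamma_j$ near $a_j$ as a graph over a small ball $B\subset\R^n$.

\begin{proposition}\label{p:R}
For small $\delta$, $R_j-X_jY_j$ is negligible in Hilbert--Schmidt norm. Here $X_j(x,p)$ and $Y_j(p,y)$ are kernels on $e^{-i\theta}B\times e^{-i\theta}B$, extended by zero, of the form $s^{n/2}e^{-s\dist}b$, where $b$ is a symbol with leading value $(\pi d)^{-n/2}$ at the origin.
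\end{proposition}
\begin{proof}
By \eqref{crude}, $|R_j|\le e^{-c\delta T(1+|x|+|y|)}$ outside a compact set independent of $\delta$. It therefore suffices to work near a fixed real pair $(x_0,y_0)$ and to choose $\delta$ after taking a finite cover.

Put $\Phi(x,y,p)=|p-x|+|p-y|$. The unit vectors from $x_0$ and $y_0$ to $p\in\Gamma$ have last components of the same sign. So at a critical point of $\Phi(x_0,y_0,\cdot)|_\Gamma$ their sum is $\beta\nu$ with $\beta\ne0$, and each has normal component $\beta/2$. Use a $G^\sigma$ partition of unity. By Lemma \ref{l:ns} only neighborhoods of critical points matter. There are three cases.

\emph{Case 1: $\beta>0$.} Near such a point, $v=P(p+\omega t\nu,y)$ solves $\cP v=0$. It is $O(A)$ for small $t$, because $\partial_\nu|p-y_0|>0$. Lemma \ref{l:loc} gives $w_y=O(Ae^{-cT})$ there.

\emph{Case 2: $\beta<0$ and $(x_0,y_0)\ne0$.} The function $\Phi$ is jointly convex, and $\nabla_p\Phi\cdot(a_j-p)=\beta\nu\cdot(a_j-p)\ge0$. Hence
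\[
x_0\cdot\nabla_x\Phi+y_0\cdot\nabla_y\Phi\ge\Phi(x_0,y_0,p)-\Phi(0,0,a_j)>0 .
\]
So on a small neighborhood $U$ of the critical point,
\[
\sup_U\Im\dist(\cdot,x)+\sup_U\Im\dist(\cdot,y)\le-c\theta .
\]
By Lemma \ref{l:loc} with $v=0$, we may cut off $P(\cdot,y)$ to $U$ before applying $\mathcal N$. The contribution is $O(e^{-c\delta T}+Ae^{-cT})$.

\emph{Case 3: $\beta<0$ and $(x_0,y_0)=0$.} The critical point is $a_j$. Let $\phi$ be the analytic solution of the eikonal equation with $\phi=\dist(\cdot,y)$ and $\partial_\nu\phi=-\partial_\nu\dist(\cdot,y)$ on $\Gamma$. Put
\[
v=s^{n/2}e^{-s\phi}\sum_{i\le T}b_is^{-i},\qquad (2\nabla\phi\cdot\nabla+\Delta\phi)b_i=\Delta b_{i-1},\quad b_{-1}=0,
\]
with $v=P(\cdot,y)$ and $b_i=0$ for $i\ge1$ on $\Gamma$. Cauchy's estimates on $T$ nested domains give $|b_i|\le C(CT^2)^i$. Since $T^2h\le h^{1/3}$, the sum is a symbol. At the points $p+\omega t\nu$ we have $v=O(A)$ and $\cP v=O(A(Ch^{1/3})^{T})$. Lemma \ref{l:loc} gives
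\begin{equation}\label{wY}
w_y(p)=2sY_j(p,y)+O(Ae^{-cT}),\qquad Y_j=(2s)^{-1}\partial_\nu(P-v),
\end{equation}
for real $p$ near $a_j$. Let $X_j$ be $2sG$ times the area density. Both kernels have the stated form.

It remains to rotate the contour in $\int\chi f\,dp$, where $f=X_j(x,\cdot)Y_j(\cdot,y)$ and $\chi=1$ near $0$. We have
\[
\partial_\vartheta\int\chi(p)f(e^{-i\vartheta}p)e^{-in\vartheta}dp=i\int(p\cdot\nabla\chi)f(e^{-i\vartheta}p)e^{-in\vartheta}dp .
\]
For $x,y$ near $0$ the phase is non-stationary on $\supp\nabla\chi$. For $0\le\vartheta\le\theta$, the last step of the proof of Lemma \ref{l:ns} bounds the right side by $Ae^{-cT}$. Finally, when all variables are rotated by $\theta$, Lemma \ref{l:sign} shows that $X_j$ and $Y_j$ are negligible outside any fixed neighborhood of the origin. So all cutoffs may be replaced by that of $B$.
\end{proof}

We now fix $\delta$. As the last step shows, $B$ may be shrunk at will.

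\section{Rotation of the contour and a Grushin problem.}\label{s:gr}

\subsection{The local kernel}
The kernel of $Y_1X_2Y_2X_1$ is an integral over $w\in e^{-i\theta}B^3$. Its phase $\Psi(p,w,q)$ is real analytic and has a non-degenerate minimum $2d$ at the origin. Let $w_c(p,q)$ be the critical point in $w$, and let $S(p,q)$ be the critical value. Then $S$ is the length of the reflected ray from $q$ to $p$. It generates the billiard map and has a non-degenerate minimum at $0$.

For $p,q$ close to $0$, translate the contour to $w_c+e^{-i\theta}B^3$, and then rotate it about $w_c$ to the angle $\pi/4$. Since $\Im w_c=O(\theta(|p|+|q|))$, Lemma \ref{l:sign} makes the boundary terms negligible. Stationary phase shows that, up to a negligible error, the kernel is
\begin{equation}\label{K}
K(p,q)=s^{n/2}e^{-sS(p,q)}a(p,q;s),
\end{equation}
with $a$ a symbol. For the other $p,q\in e^{-i\theta}B$, both kernels are negligible.

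Write $S=2d+Q+S_3$ with $Q$ quadratic and $S_3$ vanishing to third order. The distance from $x$ to the point of $\Gamma_j$ over $p$ is $d/2+|x-p|^2/d+\mathsf S_jp\cdot p/2+\cdots$, where $\mathsf S_j$ is the shape operator at $a_j$. So $a_0(0,0)e^{-Q(x,y)}$ is the kernel of
\[
K_0=e^{-\mathsf S_1x\cdot x/2}e^{d\Delta/2}e^{-\mathsf S_2x\cdot x}e^{d\Delta/2}e^{-\mathsf S_1x\cdot x/2}.
\]
A Gaussian integration gives $Q=\frac12(\mathsf Ax\cdot x+\mathsf Ay\cdot y)-\mathsf Bx\cdot y$ and $a_0(0,0)=(2\pi)^{-n/2}(\det\mathsf B)^{1/2}$, where
\[
\mathsf B=(2d)^{-1}(1+d\mathsf S_2)^{-1},\qquad \mathsf A=\mathsf S_1+d^{-1}-\mathsf B>\mathsf B>0.
\]
After a linear change of coordinates, $\mathsf A=\operatorname{diag}(\coth\mu_j)$ and $\mathsf B=\operatorname{diag}(1/\sinh\mu_j)$. These are the $\mu_j$ of the Poincar\'e map, since $Q$ generates its linearization. By Mehler's formula, $K_0=e^{-H_0}$.

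\subsection{The Grushin problem}
Put $\eps=s^{-1/2}$ and
\[
b(x,y)=e^{-\eps^{-2}S_3(\eps x,\eps y)}\,a(\eps x,\eps y;s)/a_0(0,0).
\]
Let $\mathbf K$ be the operator on $L^2(\R^n)$ with kernel $K_0(x,y)b(x,y)$ for $x,y\in h^{-1/2}B$, and zero elsewhere. This kernel is $O(e^{-c(|x|^2+|y|^2)})$.

\begin{proposition}\label{p:gr}
If $c_0$ is small, then up to a non-vanishing holomorphic factor $\det(I-M)$ equals $\det(I-z\mathbf K-E)$ in $\cW_h$. Here $E$ is holomorphic, of trace class, and negligible in operator norm.
\end{proposition}
\begin{proof}
Choose angles $\theta=\theta_0<\dots<\theta_{l-1}=\pi/4$ whose successive ratios are close to $1$, with $l=O(\ln(1/h))$. Let $C_j=e^{-i\theta_j}B$ for $j<l$, and $C_l=\eps h^{-1/2}B$, whose angle is $\pi/4+o(1)$. For $|i-j|\le1$, the kernel \eqref{K} defines $K_{ij}:L^2(C_j)\to L^2(C_i)$. After a dilation, $K_{ll}=z\mathbf K$.

By Lemma \ref{l:sign}, all these operators have norm at most $h^{-C}e^{C|\tau|}$. The same lemma shows that $K_{ij}K_{jm}$ changes negligibly when $j$ is moved by one within its admissible range: rotate the middle contour and estimate the boundary term. A product of $O(l)$ factors has norm at most
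\begin{equation}\label{loss}
\exp\big(C(|\tau|+\ln(1/h))\ln(1/h)\big)\le e^{(Cc_0+o(1))T}.
\end{equation}
For small $c_0$ this does not affect negligibility. So a product of $O(l)$ operators $K_{ij}$ depends, up to a negligible error, only on its length and its end indices. Put
\[
\mathcal A=K_{l,l-1}\cdots K_{10}Y_1X_2Y_2,\qquad \mathcal B=X_1K_{01}\cdots K_{l-1,l},\qquad \mathcal K=K_{ll}.
\]
Up to negligible errors,
\[
\mathcal A\cT=\mathcal K\mathcal A,\quad \cT\mathcal B=\mathcal B\mathcal K,\quad \mathcal B\mathcal A=\cT^{2l+1},\quad \mathcal A\mathcal B=\mathcal K^{2l+1}.
\]
Consequently the matrices
\[
\begin{pmatrix}I-\cT&\mathcal B\\ \mathcal A&-\sum_{j\le2l}\mathcal K^j\end{pmatrix},\qquad
\begin{pmatrix}\sum_{j\le2l}\cT^j&\mathcal B\\ \mathcal A&-(I-\mathcal K)\end{pmatrix}
\]
are inverse to each other up to negligible errors. The first is therefore invertible, and the lower right entry of its inverse is $-(I-\mathcal K-E)$. It differs from $\operatorname{diag}(I,-I)$ by a trace class operator. Schur's formula and \eqref{RR} give the result.
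\end{proof}

The estimate \eqref{loss} is the source of the logarithm in our region.

\section{Birkhoff normal form with exponentially small errors.}\label{s:bnf}

The eigenvalues of interest are as small as $e^{-2d\tau}$. We therefore need errors that are small \emph{relative} to $K_0$.

\subsection{The formal normal form}
Let $\mathfrak A_l$ be the polynomials of degree at most $l$ in $(x,\partial_x)$. Let $\fg_l$ be the formal series $\sum_{j\ge0}\eps^jA_j$ with $A_j\in\mathfrak A_{j+l}$. Since $[\fg_l,\fg_m]\subset\fg_{l+m-2}$, the set $\mathfrak G=\exp(\eps\fg_3)$ is a group, and its conjugations preserve each $\fg_l$. The formula for the derivative of the exponential shows that a series $\mathbf X=1+O(\eps)$ lies in $\mathfrak G$ if and only if $D_{\mathbf X}:=(\partial_\eps\mathbf X)\mathbf X^{-1}\in\fg_3$.

Write $A^\flat=K_0AK_0^{-1}$ and $Z_j=(x_j+\partial_j)/\sqrt2$. Then
\[
(Z^{*\beta}Z^{\beta'})^\flat=e^{-\mu\cdot(\beta-\beta')}Z^{*\beta}Z^{\beta'},\qquad x_j^\flat=x_j\cosh\mu_j+\sinh\mu_j\,\partial_j .
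\]
Define $\Op(x^\beta y^{\beta'})=x^\beta(x^\flat)^{\beta'}$. This is a degree-preserving bijection, and $\Op(f)K_0$ has kernel $K_0(x,y)f(x,y)$. We have $A\Op(f)=\Op(A\cdot f)$, where $x_j$ acts on $f$ by multiplication and $x_j^\flat$ acts by $y_j+\sinh\mu_j\,\partial_{x_j}$.

Let $\mathbf b$ be the formal expansion of $b$ in $\eps$, and let $\mathbf W=\Op(\mathbf b)$.

\begin{lemma}\label{l:formal}
We have $\mathbf W\in\mathfrak G$. There is $\mathbf U\in\mathfrak G$ with $\mathbf U^{-1}\mathbf W\mathbf U^\flat=e^{-\mathbf F}$, where $\mathbf F=\sum_{j\ge1}\eps^jF_j$ has the algebraic properties stated in Theorem \ref{t:1}.
\end{lemma}
\begin{proof}
Put $\mathfrak p_l=\Op^{-1}\fg_l$. Then $\partial_\eps\log\mathbf b\in\mathfrak p_3$ and $\partial_x\log\mathbf b\in\eps\mathfrak p_2$. By induction on the degree,
\[
\mathbf b^{-1}(D\cdot\mathbf b)-\Op^{-1}D\in\eps\mathfrak p_{l+1}\qquad\text{for }D\in\fg_l .
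\]
So we can solve $D\cdot\mathbf b=\partial_\eps\mathbf b$ order by order with $D\in\fg_3$. This $D$ is $D_{\mathbf W}$.

Twisted conjugation by $\exp(\eps^jA)$, $A\in\mathfrak A_{j+2}$, adds $A^\flat-A$ to the $j$th coefficient of $\log\mathbf W$ and leaves the earlier ones unchanged. In this way we remove all monomials with $\mu\cdot(\beta-\beta')\ne0$. The remaining ones commute with $H_0$. The construction respects the symmetry $(\eps,x)\mapsto(-\eps,-x)$, which gives the parity.
\end{proof}

\subsection{Realization by matrices}
Let $\Pi=1_{H_0\le T}$. For matrices on its range, in the Hermite basis, use the algebra norms
\[
\|X\|_L=\sum_{\beta\in\mathbb Z^n}e^{L|\beta|}\sup_\alpha|X_{\alpha+\beta,\alpha}|,\qquad L\ge0 .
\]
They dominate the operator norm. A product of $l\le2T$ factors $x_j$ or $x_j^\flat$, compressed by $\Pi$, has norm at most $(C_L\sqrt T)^l$. For $f=\sum f_{\beta\beta'}x^\beta y^{\beta'}$ put
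\[
W(f)=\sum_{|\beta|+|\beta'|\le T}f_{\beta\beta'}\,\Pi\Op(x^\beta y^{\beta'})\Pi .
\]
By Cauchy's estimates, $\|W(f)\|_L$ is bounded by a constant times $\sup|f|$ over the polydisc of radius $4C_L\sqrt T$. Terms of degree at least $T-C$ contribute negligibly. The function $b$ is bounded on every such polydisc, because $|\eps|T^{3/2}=O(1)$.

\begin{lemma}\label{l:W}
$\mathbf K-W(b)K_0\Pi$ is negligible.
\end{lemma}
\begin{proof}
By the Gaussian bound we may restrict the kernel to $|x|,|y|\le\sqrt T$. There we may replace $b$ by its Taylor polynomial of degree $T$. Cauchy's estimates on a polydisc of radius $C'\sqrt T$ show that this polynomial is $O(e^{C(|x|^2+|y|^2)/C'})$ for $|x|+|y|\ge\sqrt T$. For large $C'$ we may therefore remove the restriction. Up to a negligible error, this gives $\sum b_{\beta\beta'}x^\beta K_0x^{\beta'}$.

Next, $x^\beta K_0x^{\beta'}=K_0^{1/3}XK_0^{1/3}$, where $X$ is $K_0^{1/3}$ multiplied on the two sides by $l=|\beta|+|\beta'|\le T$ linear combinations of the $Z_j,Z_j^*$. Hence $\|X\|\le(C\sqrt T)^l$. Since $\|(I-\Pi)K_0^{1/3}\|\le e^{-T/3}$, we may insert $\Pi$ on both sides.
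\end{proof}

Fix $N$ and put $\varpi=\exp(-(H_0-T/2)_+)$. Write $X\approx0$ if $\|X\varpi\|_L=O(h^{N/3-C})$ for all $L$, with $C$ independent of $N$ and $L$. This relation is preserved by $\flat$, and by multiplication on either side by matrices bounded in all the norms. It holds for a matrix of polynomial size in all the norms whose non-zero rows, or columns, lie in $H_0\ge T-C$. Indeed, its entries in the columns $H_0\le3T/4$ are negligible by off-diagonal decay, and $\varpi$ is negligible on the other columns.

For $\mathbf A\in\fg_l$ and $0\le t\le1$ put $\widehat{\mathbf A}=\sum_{j<N}(t\eps)^j\Pi A_j\Pi$. Since $|\eps|\sqrt T=O(h^{1/3})$,
\begin{equation}\label{hat}
\|\widehat{\mathbf A}\|_L=O(T^{l/2}),\qquad T^{-(l+m)/2}\big(\widehat{\mathbf A}\widehat{\mathbf B}-\widehat{\mathbf{AB}}\big)\approx0\quad(\mathbf B\in\fg_m).
\end{equation}
Say that a family $X_t$ \emph{realizes} $\mathbf X\in\mathfrak G$ if it is bounded in all the norms, $X_0=I$, and $\partial_tX_t\approx\eps\widehat{D_{\mathbf X}}X_t$.

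\begin{lemma}\label{l:real}
\begin{enumerate}
\item Each $\mathbf X\in\mathfrak G$ has a realization with bounded inverse, holomorphic in $\eps$. Any two realizations agree modulo $\approx$.
\item A product of realizations realizes the product.
\item If $\mathbf A\in\eps\fg_3$, then $\exp\widehat{\mathbf A}$ realizes $e^{\mathbf A}$.
\item $W(b)\approx W_1$ for a realization $W_t$ of $\mathbf W$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Solve the equation exactly. Its generator is $O(|\eps|T^{3/2})=O(1)$. If $X_t$ is this solution and $X_t'$ is another realization, then $\partial_t(X_t^{-1}X_t')\approx0$.

(2) For $B\in\mathfrak A_l$, the series $\mathbf C=\mathbf XB\mathbf X^{-1}\in\fg_l$ satisfies $\partial_\eps\mathbf C=[D_{\mathbf X},\mathbf C]$. By \eqref{hat}, $T^{-l/2}\partial_t(X_t^{-1}\widehat{\mathbf C}X_t)\approx0$. Apply this to each coefficient of $D_{\mathbf Y}$. We get $X_t\widehat{D_{\mathbf Y}}X_t^{-1}\approx(\mathbf XD_{\mathbf Y}\mathbf X^{-1})^\wedge$. Now use $D_{\mathbf{XY}}=D_{\mathbf X}+\mathbf XD_{\mathbf Y}\mathbf X^{-1}$.

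(3) The matrix $\widehat{\mathbf A}$ is bounded, and
\[
(\partial_te^{\widehat{\mathbf A}})e^{-\widehat{\mathbf A}}=\int_0^1e^{u\ad\widehat{\mathbf A}}\,\partial_t\widehat{\mathbf A}\,du .
\]
Expand by Taylor's formula in $u$ to order $N$ and use \eqref{hat}. The remainder is $\approx0$, because $(\ad\mathbf A)^N\partial_\eps\mathbf A$ lies in $\fg_3$ and is $O(\eps^N)$.

(4) Truncate the symbol $a$ after $N$ terms. This changes $W(b)$ by $O(h^N)$ and makes $b=b(\eps)$ holomorphic near $\eps=0$. Put $W_t=W(b(t\eps))$, and let $D$ be the sum of the first $N$ terms of $D_{\mathbf W}$. The function $f=b^{-1}(\partial_\eps b-D\cdot b)$ is a power of $\eps$ times a holomorphic function of $(\eps x,\eps y,\eps)$. Its expansion lies in $\mathfrak p_3$ and is $O(\eps^N)$. So $\eps^3f$ vanishes to order $N+3$ in these variables, and $f=O(T^{3/2}h^{N/3})$ on our polydiscs. Thus $W(\partial_\eps b)\approx W(D\cdot b)$. Finally $W(D\cdot b)\approx\Pi D\Pi\,W(b)$, since the difference consists of terms of degree near $T$ and of rows near $H_0=T$.
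\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
Let $U$ be the value at $t=1$ of a realization of $\mathbf U$, extended by the identity off the range of $\Pi$. By Lemmas \ref{l:formal} and \ref{l:real},
\[
U^{-1}W(b)U^\flat=e^{-F^{N-1}}+X,\qquad X\approx0,\quad\|X\|=O(1).
\]
By Proposition \ref{p:gr} and Lemma \ref{l:W}, the resonances are the zeros of the determinant of
\[
I-z(e^{-F^{N-1}}+X)K_0\Pi-E',
\]
with $E'$ negligible. Put $\Pi_0=1_{H_0\le c_1T}$, with $c_1<1/2$ so small that $z^{-1}E'K_0^{-1}\Pi_0$ is negligible. We have $X\Pi_0=O(h^{N/3-C})$. On the range of $I-\Pi_0$ our operator differs negligibly from the identity, because $|z|=e^{o(T)}$. Its Schur complement on the range of $\Pi_0$ is therefore
\[
I-z\big(e^{-F^{N-1}}+O(h^{N/3-C})\big)K_0 .
\]
As $N$ is arbitrary, and neither $c_0$ nor $c_1$ depends on it, the theorem follows.
\end{proof}

\section{The model problem.}\label{s:model}

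\begin{proof}[Proof of Corollary \ref{c:1}]
Take $N=1$. The matrix in \eqref{det} is
\[
\big(I-(e^{-F^r}-I+\mathcal E)\,zK_0(I-zK_0)^{-1}\big)(I-zK_0).
\]
On the eigenspace $H_0=E$ we have $\|e^{-F^r}-I\|\le Ch^{1/2}E^{3/2}$. If $E\ge2d\tau+1$, then $|ze^{-E}/(1-ze^{-E})|\le Ce^{2d\tau-E}$. Otherwise this quotient is at most $C/\min(1,\Delta_E)$, where $\Delta_E$ is the distance from $\lambda$ to the pseudo-poles belonging to $E$. So outside the discs the first factor is within $1/2$ of the identity. Apply the argument principle along the linear homotopy of that factor to $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
Under \eqref{NR}, each $F_j$ is a polynomial in the operators $Z_i^*Z_i$. In the symmetric case all $\mu_i$ are equal and the whole construction commutes with $O(n)$. Each eigenspace of $H_0$ is then a sum of pairwise inequivalent spaces of spherical harmonics, on which the $F_j$ are scalars. In both cases $F_j=0$ for odd $j$. Moreover, there is an orthonormal basis indexed by $\alpha\in\N^n$ in which $H_0=\mu\cdot(\alpha+\frac12)$ and $F_{2j}=p_j(\alpha)=O((1+|\alpha|)^{j+1})$.

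So $\cT_0=I-ze^{-F^r}K_0$ is diagonal. Its determinant vanishes at the roots of
\begin{equation}\label{BS}
2id\lambda+\mu\cdot(\alpha+\tfrac12)+\sum_{1\le j\le r/2}(i\lambda)^{-j}p_j(\alpha)=2\pi im .
\end{equation}
For $|\alpha|=O(T)$, the sum is $O(h^{1/3})$ and its derivative is $O(h^{4/3})$. There is thus one simple root near each $\lambda^0_{\alpha,m}$, and
\[
\|\cT_0^{-1}\|+\|zK_0\cT_0^{-1}\|\le C/\min(1,\dist(\lambda,\text{roots})).
\]
The matrix in \eqref{det} is $(I-\mathcal EzK_0\cT_0^{-1})\cT_0$. As in the previous proof, the resonances lie in the discs of radius $Ch^N$ about the roots, and each component of their union contains equally many resonances and roots. For each $m$ there are $O(T^n)$ roots, so the components have diameter $O(h^{N-n})$. We match roots and resonances inside each component. No separation of the roots is needed.

Divide \eqref{BS} by $m$ and apply the implicit function theorem to $\lambda/m$, with the small parameters $\mu\cdot(\alpha+\frac12)/m$ and $p_j(\alpha)/m^{j+1}$. This gives the expansion of the roots, with the stated coefficients and remainders. Letting $N=N(m)$ tend slowly to infinity gives one labelling valid for all orders.
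\end{proof}

All our reductions were conjugations or Schur complements with entries bounded by \eqref{loss}. Hence, in the setting of Theorem \ref{t:2} and at distance at least $h^2$ from the resonances,
\begin{equation}\label{resolvent}
\|(I-\cT)^{-1}\|\le\exp\big(C(|\tau|+\ln(1/h))\ln(1/h)\big).
\end{equation}

\section{Instability of the deep poles.}\label{s:inst}

Let $n=1$ and $\sigma=3$. In this section $k$ is the parameter of Theorem \ref{t:3}, $h=1/k$, and $T=k^{1/3}$. Put $\alpha=\lceil5\ell/\ln k\rceil$, and let $\lambda_0=\lambda(\alpha,m)$ with $|\pi m/d-k|\le\pi/d$. This resonance is simple. Let $\mathcal C$ be a circle of small fixed radius about it. On $\mathcal C$ we have $\tau\asymp\alpha$. If the constant $c$ of Theorem \ref{t:3} is small, factors $k^{C\alpha}$ and \eqref{resolvent} do not affect negligibility.

\subsection{Variation of the boundary}
Let $\rho$ be supported in $I$, with $\|\rho\|_{C^j}\le C_jk^j$. Let $D(\lambda,t)=\det(I-M_t)$ correspond to the boundary $p+t\rho(p)\nu(p)$. For complex $|t|\le k^{-4}$, the length element, the curvature and its derivative change by $O(h)$. So Lemma \ref{l:HL} persists, and $M_t$ is holomorphic in $t$.

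Differentiating the boundary condition gives $\partial_tR_1(\cdot,y)=H_{1,+}(\rho w_y)$ at $t=0$. Since $\mathcal N$ is symmetric, this equals $\int\rho\,\tilde w_xw_y\,dp$, where $\tilde w_x=(\partial_\nu-\mathcal N)G(x,\cdot)$. With the bilinear pairing on $\Sigma_\theta$,
\begin{equation}\label{var}
\partial_t\log D|_{t=0}=-\int\rho(p)\mathcal G(p,\lambda)\,dp,\qquad
\mathcal G=\big\langle w_\bullet(p),R_2(I-\cT)^{-1}\tilde w_\bullet(p)\big\rangle .
\end{equation}

For real $p$ near $a_1$, the function $w_\bullet(p)$ equals $2sY_1(p,\cdot)$ up to a negligible error in $L^2(\Sigma_\theta)$. For $y$ near $0$ this is \eqref{wY}. For the other $y$ it follows, after decreasing $\delta$, from Lemma \ref{l:loc} with $v=0$ and from \eqref{crude}. In the same way $\tilde w_\bullet(p)$ is given by a kernel $\tilde X(\cdot,p)$ of the same form as $X_1$, with non-zero leading symbol. These functions have norm at most $e^{C\delta|p|^2T+o(T)}$. We take $I$ so close to $a_1$ that this factor too does not affect negligibility.

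\subsection{Growth of the resonant states}

\begin{lemma}\label{l:big}
There is a real $\rho$ supported in $I$, with $|\partial^j\rho|\le C^{j+1}(k+j^2)^j$, such that $\big|\int\rho\,\Res_{\lambda_0}\mathcal G\,dp\big|\ge k^{\alpha/4}$.
\end{lemma}
\begin{proof}
\emph{Quasimodes.} The unstable curve of the billiard map has an analytic generating function $\phi(p)=p^2/2+\cdots$. The function $q\mapsto S(p,q)-2d+\phi(q)$ has critical value $\phi(p)$ and critical point $q(p)=e^{-\mu}p+\cdots$. Let $\xi=p+\cdots$ be the real analytic Koenigs coordinate, so that $\xi(q(p))=e^{-\mu}\xi(p)$.

Let $f$ be holomorphic and bounded on $|\xi|\le r$. Use the Morse lemma and the contour deformation that led to \eqref{K}. With $K$ integrated over $e^{-i\theta}B$, and for $p\in e^{-i\theta}B$ or $p\in I$, we get up to a negligible error
\begin{equation}\label{L}
K(e^{-s\phi}f)=ze^{-s\phi}\cL f,\qquad
\cL f(p)=s^{1/2}\int e^{-sw^2}b(p,w;s)f\big(q(p)+O(w)\big)\,dw .
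\end{equation}
Here $b$ is a symbol and $w\in e^{-i\pi/4}[-ck^{-1/7},ck^{-1/7}]$. Cutting the contour at this length costs $O(e^{-ck^{5/7}})$.

The multiplier $m_0(p)=\sqrt\pi\,b_0(p,0)$ has $m_0(0)=e^{-\mu/2}$. Conjugate $\cL$ by the non-vanishing function $U(p)=\prod_{j\ge0}e^{\mu/2}m_0(q^{\circ j}(p))$. This makes the multiplier constant. Use the algebra norms $\|\sum f_j\xi^j\|_\varrho=\sum|f_j|\varrho^j$, for $k^{-1/7}\le\varrho\le r$. We have
\[
\|(\xi+O(w))^j-\xi^j\|_\varrho\le\varrho^j(e^{Cj|w|/\varrho}-1),\qquad h^{1/2}T/\varrho\le k^{-1/42}.
\]
Hence, uniformly in $\varrho$,
\[
\|\cL\xi^j-e^{-\mu(j+1/2)}\xi^j\|_\varrho\le
\begin{cases}o(1)\,e^{-\mu j}\varrho^j,&j\le T,\\ Ce^{-\mu j/2}\varrho^j,&j>T.\end{cases}
\]
Take the Riesz projection on a circle of radius $ce^{-\mu\alpha}$ about $e^{-\mu(\alpha+1/2)}$. By a Neumann series it is within $o(1)$ of the projection on $\xi^\alpha$, in all these norms. We obtain an eigenvalue $\kappa(\lambda)=e^{-\mu(\alpha+1/2)}(1+o(1))$ and an eigenfunction $f$, both holomorphic in $\lambda$, with
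\begin{equation}\label{growth}
f=\xi^\alpha(1+o(1))\ \text{ for }k^{-1/7}\le|\xi|\le r,\qquad |f|\le2k^{-\alpha/7}\ \text{ for }|\xi|\le k^{-1/7}.
\end{equation}
Put $u_0=e^{-s\phi}Uf$. Construct $v_0=e^{-s\tilde\phi}\tilde U\tilde f$ in the same way from the transposed kernel. Then $u=X_1u_0$ and $v=(Y_1X_2Y_2)^{t}v_0$ are eigenvectors of $\cT$ and $\cT^t$ up to negligible errors. By \eqref{growth}, their norms are at least $k^{-C\alpha}$.

\emph{The residue.} Let $\mathcal R$ be the residue of $(I-\cT)^{-1}$ at $\lambda_0$; it has rank one. On $\mathcal C$ we have $(I-\cT)^{-1}u=u/(1-z\kappa)$ up to a negligible error. The function $1-z\kappa$ has one zero inside $\mathcal C$, with derivative $2id+o(1)$. Integrate over $\mathcal C$ against $1$ and against $\lambda-\lambda_0$. We find that this zero is negligibly close to $\lambda_0$, and that at $\lambda_0$, up to negligible errors,
\[
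\mathcal Ru=c'u,\qquad \mathcal R^tv=c''v,\qquad c',c''=(2id)^{-1}+o(1).
\]
Because $\mathcal R$ has rank one,
\begin{equation}\label{rank}
\langle v,\mathcal Ru\rangle\,\Res_{\lambda_0}\mathcal G(p)=\langle w_\bullet(p),R_2\mathcal Ru\rangle\,\langle\mathcal R^tv,\tilde w_\bullet(p)\rangle .
\end{equation}

Up to a negligible error, $\langle v,\mathcal Ru\rangle=c'\int u_0v_0\,dp$. Rotate the contour to the angle $\pi/4$ and use \eqref{growth}. This shows that $\langle v,\mathcal Ru\rangle=O(C^\alpha k^{-2\alpha/7})$.

On $I$, the first factor on the right of \eqref{rank} is $2sc'u_0(p)(1+o(1))$, by \eqref{L}. The second is $c''$ times the transpose of $Y_1X_2Y_2\tilde X$ applied to $v_0$. This kernel has the form \eqref{K} with another elliptic symbol. So \eqref{L} and \eqref{growth} show that the second factor is $v_0(p)(1+o(1))$ times a non-vanishing function independent of $k$. Altogether, on $I$,
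\[
\Res_{\lambda_0}\mathcal G(p)=C_k\,e^{-s(\phi+\tilde\phi)}(\xi\tilde\xi)^\alpha\,g(p)(1+o(1)),\qquad |C_k|\ge C^{-\alpha}k^{2\alpha/7},
\]
where $\tilde\xi$ is the Koenigs coordinate of the transposed problem. The function $g$ is continuous, independent of $k$, and $g(0)\ne0$. So its argument is almost constant on $I$. Fix a non-zero $\chi\ge0$ of class $G^2$ supported in $I$. One of the real and imaginary parts of $\chi e^{i\Re\lambda_0(\phi+\tilde\phi)}$ is then the required $\rho$, since $2/7>1/4$.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{t:3}]
Take $\rho$ from Lemma \ref{l:big}. Let $\mathcal D$ be the disc about $k$ of radius $R=C\alpha\ge10$, with $C$ so large that $\mathcal C$ lies in $|\lambda-k|<R/4$. For small $c$ we have $\mathcal D\subset\cW_h$, and the original pair is regular in $\mathcal D$. Suppose that the pair displaced by $t\rho$ is regular in $\mathcal D$ for all real $|t|\le e^{-\ell}$. Put
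\[
\mathcal Q(\lambda,t)=\frac{D(\lambda,t)}{D(\lambda,0)}=\det\big(I-(I-M)^{-1}(M_t-M)\big).
\]
We need two bounds for $\mathcal Q$.

First, by Green's formula, $H_{1,+}f$ extends holomorphically to a fixed complex neighborhood of $\Omega_2$, with bound $e^{Ck}\|f\|$. Piecewise Taylor approximation shows that the $j$th singular value of $M_t$ is at most $e^{Ck-c\sqrt j}$. We also have $(I-M)^{-1}=I+\mathrm{In}_1R_2(I-\cT)^{-1}\mathrm{Out}_1$. With \eqref{resolvent} this gives
\begin{equation}\label{Qup}
|\mathcal Q|\le e^{Ck^3}\qquad\text{for complex }|t|\le k^{-4},
\end{equation}
at points of $\mathcal D$ at distance at least $k^{-2}$ from the original resonances.

Second, on $\Im\lambda=-1$ we have $\|(I-M)^{-1}\|\le k^C$. Indeed, the solution outside both obstacles with data $(f,0)$ is polynomially bounded there, by the spectral theorem. Green's formula splits it into the parts radiated by $\Gamma_1$ and by $\Gamma_2$, and the first has trace $(I-M)^{-1}f$ on $\Gamma_1$. Also $M_t-M$ has trace norm at most $|t|k^C$. So $\mathcal Q=1+O(|t|k^C)$ on this line.

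Choose a circle $|\lambda-k|=R'\in[0.9R,R)$ at distance at least $1/k$ from the resonances and from $\partial\mathcal D$. By regularity, the zeros $\lambda_j(t)$ of $D(\cdot,t)$ inside it can be paired with the $\lambda_j(0)$ within $O(k^{-N_0})$. There are at most $k$ of them. For real $|t|\le e^{-\ell}$, the function
\[
\mathcal Q_1=\mathcal Q\prod_j\frac{\lambda-\lambda_j(0)}{\lambda-\lambda_j(t)}
\]
is holomorphic and zero-free inside this circle, and bounded there by $e^{Ck^3}$. On $\Im\lambda=-1$ it equals $1+O(k^{1-N_0})$, provided $\ell\ge C\ln k$ with $C$ large. The Borel--Carath\'eodory inequality gives $|\log\mathcal Q_1|\le Ck^3$ on $|\lambda-k|\le3R/4$. The two-constants theorem then gives, on $|\lambda-k|\le R/4$,
\[
|\log\mathcal Q_1|\le Ck^{(1-N_0)\vartheta+3(1-\vartheta)}
\]
with an absolute $\vartheta>0$. Fix $N_0\geq 3$ so that the exponent is negative. Then $|\mathcal Q|\le2$ for $\lambda\in\mathcal C$ and real $|t|\le e^{-\ell}$.

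By \eqref{Qup}, the Taylor polynomial of $\mathcal Q(\lambda,\cdot)$ of degree $Ck^3$ approximates it within $1$ on this interval. Bernstein's inequality gives $|\partial_t\mathcal Q(\lambda,0)|\le Ck^3e^\ell$ on $\mathcal C$. By \eqref{var} and Lemma \ref{l:big},
\[
e^{5\ell/4}\le k^{\alpha/4}\le Ck^3e^{\ell}.
\]
This is false for $\ell\ge13\ln k$ and $k$ large. So some displacement $t\rho$, $|t|\le e^{-\ell}$, is not regular in $\mathcal D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:2}]
Start from two discs and apply Theorem \ref{t:3} repeatedly. At step $j$, take the arc within $1/j$ of $a_1$ and disjoint from the earlier arcs. Take $\ell=A_j\ln k$ with $A_j>j$ fixed and large. The disc $\mathcal D_j$ then has a radius independent of $k$. So for $k=k_j$ large it lies in $\Im\lambda<\Theta(\Re\lambda)$, and the displacement is as small as we wish in $C^j$. Each new pair satisfies (H) with $\sigma=3$.

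Resonances depend continuously on the boundary, so failure of regularity in $\mathcal D_j$ persists if the later displacements are small enough. The limit pair is smooth and strictly convex. It has the same Taylor series at $a_1,a_2$ as the two discs, hence the same points $\lambda^r_{\alpha,m}$. It is regular in none of the $\mathcal D_j$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGR} C. Bardos, J.-C. Guillot, J. Ralston, \emph{La relation de Poisson pour l'\'equation des ondes dans un ouvert non born\'e}, Comm. Partial Differential Equations 7 (1982).
\bibitem{BLR} C. Bardos, G. Lebeau, J. Rauch, \emph{Scattering frequencies and Gevrey 3 singularities}, Invent. Math. 90 (1987).
\bibitem{BFRZ} J.-F. Bony, S. Fujii\'e, T. Ramond, M. Zerzeri, \emph{An example of resonance instability}, arXiv:2005.10035.
\bibitem{DW} S. Dyatlov, A. Waters, \emph{Lower resolvent bounds and Lyapunov exponents}, arXiv:1508.04051.
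\bibitem{Ge} C. G\'erard, \emph{Asymptotique des p\^oles de la matrice de scattering pour deux obstacles strictement convexes}, M\'em. Soc. Math. France 31 (1988).
\bibitem{GS} C. G\'erard, J. Sj\"ostrand, \emph{Semiclassical resonances generated by a closed trajectory of hyperbolic type}, Comm. Math. Phys. 108 (1987).
\bibitem{HL} T. Harg\'e, G. Lebeau, \emph{Diffraction par un convexe}, Invent. Math. 118 (1994).
\bibitem{Ia} A. Iantchenko, \emph{Scattering poles near the real axis for two strictly convex obstacles}, Ann. Henri Poincar\'e 8 (2007), 513--568.
\bibitem{IS} A. Iantchenko, J. Sj\"ostrand, \emph{Birkhoff normal forms for Fourier integral operators II}, Amer. J. Math. 124 (2002).
\bibitem{Ik} M. Ikawa, \emph{On the poles of the scattering matrix for two strictly convex obstacles}, J. Math. Kyoto Univ. 23 (1983).
\bibitem{Ik2} M. Ikawa, \emph{Asymptotics of scattering poles for two strictly convex obstacles}, in Long Time Behaviour of Classical and Quantum Systems, World Scientific, 2001.
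\bibitem{JMA} J. L. Jaramillo, R. Panosso Macedo, L. Al Sheikh, \emph{Pseudospectrum and black hole quasi-normal mode (in)stability}, arXiv:2004.06434.
\bibitem{Le} G. Lebeau, \emph{R\'egularit\'e Gevrey 3 pour la diffraction}, Comm. Partial Differential Equations 9 (1984).
\bibitem{LR} H. Louati, M. Rouleux, \emph{Semi-classical resonances associated with a periodic orbit of hyperbolic type}, arXiv:1606.06180.
\bibitem{NSZ} S. Nonnenmacher, J. Sj\"ostrand, M. Zworski, \emph{Fractal Weyl law for open quantum chaotic maps}, Ann. of Math. 179 (2014).
\bibitem{Sj2} J. Sj\"ostrand, \emph{Semi-excited states in nondegenerate potential wells}, Asymptotic Anal. 6 (1992).
\bibitem{Sj} J. Sj\"ostrand, \emph{Resonances associated to a closed hyperbolic trajectory in dimension 2}, Asymptot. Anal. 36 (2003).
\bibitem{SZ} J. Sj\"ostrand, M. Zworski, \emph{The complex scaling method for scattering by strictly convex obstacles}, Ark. Mat. 33 (1995).
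\bibitem{SZ2} J. Sj\"ostrand, M. Zworski, \emph{Elementary linear algebra for advanced spectral problems}, Ann. Inst. Fourier 57 (2007).
\bibitem{Wi} R. F. Williams, \emph{Classification of subshifts of finite type}, Ann. of Math. 98 (1973).
\end{thebibliography}

\end{document}
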